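\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\bb}{\mathbf b}
\newcommand{\ba}{\mathbf a}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator*{\Res}{Res}

\title{Odd moments of squarefree numbers in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let
\[ M_k(H):=\lim_{X\to\infty}\frac1X\int_0^X\Big(\sum_{x<n\le x+H}\mu^2(n)-\frac H{\zeta(2)}\Big)^kdx. \]
We show that for every odd $k\ge3$ there are infinitely many integers $H$ with $M_k(H)<-c_kH^{(k-2)/4}$, and that on RH $M_k(H)\ll H^{(k-2)/4+\epsilon}$ in mean square. The previous bound was $H^{k/4-c/k}$. For smoothly weighted intervals we find the exact exponent unconditionally, in terms of the zeros of $\zeta$, and on RH we give an explicit formula. We also show that the even moments are Gaussian with error $O(H^{(k-2)/4+\epsilon})$.
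\end{abstract}

\section{Introduction}
Let
\[ E(x,H):=\sum_n\mu^2(n)\varphi\Big(\frac{n-x}H\Big)-\frac H{\zeta(2)}\int_{\mathbb R}\varphi \]
be the error in the count of squarefree numbers near $x$, and let
\[ M_k(H):=\lim_{X\to\infty}\frac1X\int_0^XE(x,H)^kdx. \]
The \emph{weight} $\varphi$ is real, compactly supported, of bounded variation and not almost everywhere zero. The classical case is the \emph{sharp} weight $\mathbf 1_{(0,1]}$ with $H$ an integer, where the integral is the usual average over integers $x$.

In that case Hall proved $M_2(H)\sim CH^{1/2}$ \cite{hall1} and $M_k(H)\ll H^{(k-1)/2}$ \cite{hall2}. Nunes \cite{nunes} lowered the exponent to $k/4+\epsilon$ and raised the problem of further cancellation for odd $k$. Gorodetsky, Mangerel and Rodgers \cite{gmr} then proved
\[ M_k(H)=\mu_kM_2(H)^{k/2}+O\big(H^{k/4-c/k}\big) \]
for some $c>0$, where $\mu_k$ is the $k$-th moment of the standard Gaussian. For odd $k$ this is only an upper bound. We know of no better one, and of no lower bound, so the size of the odd moments has remained open.

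We determine it here. The first step reduces every odd moment to the third. Throughout, $\delta$ is a small positive absolute constant, and $\Theta$ is the supremum of the real parts of the zeros of $\zeta$.

\begin{theorem}\label{t1}
For any weight and $H\ge2$ we have $M_2(H)\asymp H^{1/2}$ for large $H$, $M_3(H)\ll H^{1/2+\epsilon}$, and
\begin{align*}
M_k(H)&=\mu_kM_2(H)^{k/2}+O\big(H^{(k-2)/4+\epsilon}\big)&&(k\text{ even}),\\
M_k(H)&=\tbinom k3\mu_{k-3}M_2(H)^{(k-3)/2}M_3(H)+O\big(H^{(k-2)/4-\delta}\big)&&(k\ge3\text{ odd}).
\end{align*}
\end{theorem}

\begin{theorem}\label{t2}
Take the sharp weight and let $k\ge3$ be odd. There is $c_k>0$ such that $M_k(H)<-c_kH^{(k-2)/4}$ for infinitely many integers $H$. Moreover
\[ \Big(\frac1H\int_H^{2H}M_k(h)^2dh\Big)^{1/2}\ll H^{(k-3)/4+\Theta/2+\epsilon}, \]
and on RH the right side is $H^{(k-2)/4+\epsilon}$.
\end{theorem}

\begin{theorem}\label{t3}
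Let $k\ge3$ be odd.

(i) Every smooth weight satisfies $M_k(H)\ll H^{(k-3)/4+\Theta/2+\epsilon}$, and no exponent below $(k-3)/4+\Theta/2$ is valid for all smooth weights. In particular, RH holds if and only if $M_k(H)\ll H^{(k-2)/4+\epsilon}$ for all smooth weights and all $\epsilon>0$.

(ii) On RH every smooth weight satisfies
\[ M_3(H)=C_\varphi H^{1/4}+\sum_\varrho\Res_{s=\varrho/2}\frac{Z(s)H^s}{\zeta(2s)}+O\big(H^{1/4-\delta}\big), \]
which with Theorem \ref{t1} evaluates $M_k(H)$. Here $Z$ is the continuation of the series \eqref{Z}, and the non-trivial zeros $\varrho$ are summed up to a suitable sequence of heights. If $\hat\varphi\ge0$ and $\hat\varphi(0)>0$ then $C_\varphi<0$.
\end{theorem}

Any bound for $\Theta$ can be inserted. The preprint \cite{openai} states $\Theta\le7/8$, and an announcement of RH by Alp\"oge is reported in \cite[\S6.2]{guo}; our proofs use neither. In the classical case the average over $x\le X$ is $M_k(H)+O(H^kX^{-1/3+\epsilon}+1)$ by \cite[\S1.2]{gmr}, so the results also describe intervals of length $H\le X^{1/(3k)-\epsilon}$. We do not prove the upper bound of Theorem \ref{t2} pointwise, and we do not claim that the error term for even $k$ is optimal.

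The corresponding problem for primes and reduced residues was studied by Kuperberg \cite{kup} and by Bloom and Kuperberg \cite{bk}, who also describe an asymptotic formula of de la Bret\`eche for $k=3$. There the third moment has the same power of $H$ as the variance. For squarefree numbers, on RH, it has only half that power.

The proof starts from Hall's expansion of $M_k$ over the solutions of
\[ \frac{a_1}{d_1^2}+\dots+\frac{a_k}{d_k^2}=0. \]
For Theorem \ref{t1} we must bound the solutions with no vanishing subsum. As in \cite{bk}, we sort primes according to which denominators they divide. We then choose the fractions one at a time in a random order, each subject to a congruence imposed by the earlier ones. This is enough except when $k=4$ or $5$, where we choose ratios of fractions instead.

We treat $M_3$ as a single exact contour integral. Keeping such integrals exact is how Parry \cite{parry}, refining Hooley \cite{hooley}, saves a power in the third moment of primes in progressions. In that problem the terms involving zeros cancel. Here a factor $1/\zeta(2s)$ survives, and it multiplies a series over the rational points of diagonal conics. That series has a pole at $s=1/4$, and the bias is negative because $\zeta(1/2)<0$.

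Section 2 deduces the theorems from two lemmas, which are proved in Sections 3 and 4.

\section{Proofs of the theorems, subject to Lemmas \ref{count} and \ref{mellin}}
Notation: $\sigma=\Re s$, $t^+=\max(t,0)$, $\hat\varphi(\xi)=\int\varphi(t)e(\xi t)dt$ and $D=H^{1/2}$. Implied constants may depend on $k$, $\varphi$ and $\epsilon$.

Let $\mathcal R$ be the set of non-zero rationals with cubefree denominator. We write $\rho\in\mathcal R$ as $a/d^2$, where $d$ is the radical of the denominator. Thus $p^2\nmid a$ for $p\mid d$. Put
\[ g(\rho):=\frac1{\zeta(2)}\prod_{p\mid d}\frac{-1}{p^2-1},\qquad f(\rho):=g(\rho)H\hat\varphi(H\rho),\qquad w(\rho):=\min\Big(\frac H{d^2},\frac1{|a|}\Big), \]
with $g=0$ outside $\mathcal R$. Since $\hat\varphi(\xi)\ll\min(1,1/|\xi|)$, we have $f\ll w\le1$.

Let $T_k$ be the sum of $w(\rho_1)\cdots w(\rho_k)$ over the solutions of $\rho_1+\dots+\rho_k=0$ in $\mathcal R$ in which no non-empty proper subsum vanishes. Clearly $T_2\ll\sum_d\min(1,H/d^2)\ll D$.

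\begin{lemma}\label{count}
For $H\ge2$ and some absolute $\delta_0>0$,
\begin{align}
T_k&\ll D^{k/3+\epsilon}\qquad(k\ge3),\label{Tk}\\
T_4&\ll D^{1+\epsilon},\label{T4}\\
T_5&\ll D^{3/2-\delta_0}.\label{T5}
\end{align}
\end{lemma}

Every solution splits into minimal vanishing blocks. So the sum in
\begin{equation}\label{fourier}
M_k(H)=\sum_{\substack{\rho_1+\dots+\rho_k=0\\ \rho_i\in\mathcal R}}f(\rho_1)\cdots f(\rho_k)
\end{equation}
converges absolutely, for every $H>0$ since $w$ increases with $H$. This identity is the continuous form of the expansion in \cite{hall2,gmr}. To prove it, replace $\mu^2(n)$ by
\[ \prod_{p\le z}\Big(1-\frac1{p^2}\sum_{b\bmod p^2}e(bn/p^2)\Big) \]
and $1/\zeta(2)$ by the mean of this function. For fixed $H$ this alters $E(x,H)$ by a bounded function of mean modulus $O(1/z)$. The new function is periodic. Its Fourier coefficients are supported on $\mathcal R$, are $O(w(\rho))$, and tend to $f(\rho)$. So \eqref{fourier} follows by dominated convergence as $z\to\infty$.

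\begin{proof}[Proof of Theorem \ref{t1}]
We have $M_2\ll T_2$ and $M_3\ll T_3$. Also $|\hat\varphi|\gg1$ on some interval of positive reals, so for large $H$ the terms $\rho=1/d^2$ give $M_2=\sum|f(\rho)|^2\gg D$.

Call a partition of $\{1,\dots,k\}$ \emph{main} if it consists of pairs, together with one triple when $k$ is odd. The stated main terms count each solution in \eqref{fourier} once for every main partition on whose blocks it vanishes. We must bound the solutions counted more than once or not at all.

Suppose a solution vanishes on the blocks of two main partitions $\pi\ne\pi'$. Some pair of $\pi'$ is not a block of $\pi$. It cannot lie inside the triple of $\pi$, since no $\rho_i$ is zero. So it joins two blocks of $\pi$. One of these is a pair, and that pair is determined by the other block. Such solutions contribute $O(D^{k/2-1})$ for even $k$ and $O(D^{(k-5)/2}T_3)=O(D^{k/2-3/2+\epsilon})$ for odd $k$.

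The solutions not counted contribute $\ll\sum_\pi\prod_{B\in\pi}T_{|B|}$, summed over the non-main partitions with no singletons. Compared with $D^{j/2}$, and ignoring $\epsilon$, a block of size $j$ saves
\[ D^{1/2}\ (j=3),\qquad D\ (j=4),\qquad D^{1+\delta_0}\ (j=5),\qquad D^{j/6}\ (j\ge6). \]
For even $k$ there is a block of size at least $4$ or there are two triples, so we save $D$. For odd $k$ there is an odd block of size at least $5$, or a triple and a block of size at least $4$, or three triples. So we save $D^{1+\min(\delta_0,1/6)}$.
\end{proof}

Call a weight \emph{positive} if it is the sharp weight, or if it is smooth with $\hat\varphi\ge0$ and $\hat\varphi(0)>0$.

\begin{lemma}\label{mellin}
For each weight there is a function $Z(s)$, holomorphic in $1/4<\sigma<1$, with the following properties.
\begin{enumerate}
\item[(a)] For $1/2<\sigma<1$ we have $\int_0^\infty M_3(H)H^{-s-1}dH=Z(s)/\zeta(2s)$, and the integral converges absolutely.
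\item[(b)] In each closed substrip, $Z(s)\ll|s|^{-1/2-\eta}$ for some $\eta>0$ if the weight is sharp, and $Z(s)\ll_j|s|^{-j}$ for all $j$ if it is smooth.
\item[(c)] For a positive weight, $Z(\sigma)\ge c/(\sigma-1/4)$ as $\sigma\to1/4^+$, with $c>0$.
\item[(d)] If $1/4<\Re s_0<1/2$ then $Z(s_0)\ne0$ for some smooth weight.
\item[(e)] For a smooth weight, $Z$ continues to $\sigma>1/4-2\delta$ with at most a simple pole at $1/4$, and its rapid decay persists.
\end{enumerate}
\end{lemma}

\begin{proof}[Proofs of Theorems \ref{t2} and \ref{t3}]
By Theorem \ref{t1} it is enough to take $k=3$.

\emph{Upper bounds.} For $\sigma\ge\Theta/2+\epsilon$ the function $1/\zeta(2s)$ grows more slowly than any power of $|s|$, by the argument of \cite[Theorem 14.2]{tit}. Invert (a) on $\sigma=3/4$ and use (b) to move to $\sigma=\Theta/2+\epsilon$. For a smooth weight the integral converges absolutely, so $M_3(H)\ll H^\sigma$. For the sharp weight $Z(s)/\zeta(2s)$ is square integrable on the new line, so Plancherel's theorem gives $\int_0^\infty M_3(H)^2H^{-2\sigma-1}dH<\infty$.

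\emph{The bias.} Let the weight be positive and suppose that $M_3(H)\ge-\eta H^{1/4}$ for all large $H$. For $1/2<\sigma<1$,
\[ \int_1^\infty\frac{M_3(H)+\eta H^{1/4}}{H^{s+1}}dH=\frac{Z(s)}{\zeta(2s)}+\frac\eta{s-1/4}-\int_0^1\frac{M_3(H)}{H^{s+1}}dH. \]
The right side is holomorphic near every point of $(1/4,1)$. By Landau's theorem \cite[Lemma 15.1]{mv} the left side converges for $\sigma>1/4$, and so it is bounded below as $s\to1/4^+$. If $\eta<c/|\zeta(1/2)|$ this contradicts (c), because $\zeta(1/2)<0$.

To pass to integers for the sharp weight, let $h\in\mathbb N$ and $0\le t<1$. The interval $(x,x+h+t]$ contains $h$ or $h+1$ integers, with frequencies $1-t$ and $t$. Hence
\[ M_3(h+t)=(1-t)M_3(h)+tM_3(h+1)+O\big(1+|M_2(h+1)-M_2(h)|\big). \]
By \eqref{fourier} the last difference is $\ll\sum g(\rho)^2\min(|\rho|^{-1},\rho^{-2})\ll\sum_dd^{-2}\log2d\ll1$. This completes Theorem \ref{t2}.

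\emph{Optimality.} If $\Theta=1/2$, use the bias for a smooth positive weight. Otherwise take a zero $\varrho$ with real part above $1/2$ and close to $\Theta$, and use (d) with $s_0=\varrho/2$. Then $Z(s)/\zeta(2s)$ has a pole at $s_0$. By (a), $M_3(H)\ll H^\theta$ is impossible for $\theta<\Re s_0$.

\emph{The explicit formula.} Use (e) to move the contour to $\sigma=1/4-\delta$, where $1/\zeta(2s)\ll1$ on RH by the functional equation. We cross at heights where $1/\zeta$ is polynomially bounded, and every unit interval contains such a height \cite[Theorem 9.7]{tit}. This gives the formula with $C_\varphi=\zeta(1/2)^{-1}\Res_{s=1/4}Z(s)$. The sign follows from (c).
\end{proof}

\section{Proof of Lemma \ref{count}}
Take a solution $\rho_i=a_i/d_i^2$ counted by $T_k$. For any set $I$ of indices,
\begin{equation}\label{integral}
\text{if $p\nmid d_i$ for all $i\notin I$, then $\sum_{i\in I}\rho_i$ is $p$-integral.}
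\end{equation}
In particular no prime divides exactly one $d_i$. For $|S|\ge2$ let $e_S$ be the product of the primes $p$ with $\{i:p\mid d_i\}=S$. The $e_S$ are pairwise coprime, and $d_i=\prod_{S\ni i}e_S$.

We split the solutions into boxes
\[ E_S\le e_S<2E_S,\qquad A_i/2<\max\Big(|a_i|,\ H^{-1}\prod_{S\ni i}E_S^2\Big)\le A_i, \]
where $E_S,A_i$ are powers of $2$. Write
\[ E_S=D^{\lambda_S},\qquad A_i=D^{2\alpha_i},\qquad\ell_i:=\sum_{S\ni i}\lambda_S,\qquad\text{so that}\quad\alpha_i\ge(\ell_i-1)^+. \]
As $w(\rho_i)\le2/A_i$, a box contributes $\ll$ its number of solutions divided by $A_1\cdots A_k$. We say that it has \emph{exponent at most $\gamma$} if this quotient is $\ll D^\gamma(HA_1\cdots A_k)^\epsilon$. The \emph{cost} of a step in the count is its contribution to the exponent, where we divide by $A_i$ in the step that chooses $a_i$. By the divisor bound, factorising a known number costs nothing.

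A lattice of determinant $m$ has $O(1+XY/m)$ pairwise non-proportional points with $|x|\le X$ and $|y|\le Y$. We apply this as follows. Given a squarefree $q$ and a residue $c$, let $J$ count the solutions of
\[ ax^2\equiv cy^2\pmod{q^2},\qquad0<|a|\le A,\quad1\le x\le X,\quad1\le y\le Y, \]
with $(x,y)=(xy,q)=1$ and $p^2\nmid a$ for $p\mid q$. Then
\begin{equation}\label{cong1}
J\ll q^\epsilon A(1+XY/q^2).
\end{equation}
Indeed $r=(c,q^2)=(a,q^2)$ divides $q$, and there are at most $2A/r$ choices of $a$. For each, $(x/y)^2$ is a given unit modulo $q^2/r$. So $(x,y)$ lies in one of $O(q^\epsilon)$ lattices of determinant $q^2/r$.

If we also require that $x=1$, that $y$ be squarefree and that $p^2\nmid a$ for $p\mid y$, then
\begin{equation}\label{cong2}
J\ll Y(1+A/q^2)\qquad\text{and}\qquad J\ll q^\epsilon(1+AY/q).
\end{equation}
The first bound comes from choosing $y$ first. The second follows from \eqref{cong1} if $q\le Y$. If $q>Y$, the vectors $(a,y^2)$ are non-proportional points of a lattice of determinant $q^2$, so $J\ll1+AY^2/q^2$.

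Now choose $\rho_1,\rho_2,\dots$ in turn. At step $j$ the $e_S$ with $\min S<j$ are known. Put
\[ q=\prod_{\max S=j}e_S,\quad y=\prod_{\min S=j}e_S,\quad u_j:=\sum_{\max S=j}\lambda_S,\quad v_j:=\sum_{\min S=j}\lambda_S. \]
By \eqref{integral}, $a_j\equiv cy^2\pmod{q^2}$ with $c$ known. So by \eqref{cong1} and \eqref{cong2} step $j$ costs at most
\begin{equation}\label{step}
\gamma_j:=\min\big\{(v_j-2u_j)^+,\ v_j-2\min(\alpha_j,u_j),\ \max(-2\alpha_j,v_j-u_j)\big\}.
\end{equation}
The last fraction is determined, so it costs only $-2\alpha_k$. Put $\beta_j:=\gamma_j+u_j-v_j$. Then $\sum\beta_j=\sum\gamma_j$, and
\begin{equation}\label{beta}
\beta_j\le(u_j-v_j-2\alpha_j)^+\le1,\qquad\beta_j\le2(u_j-\alpha_j)^+-u_j.
\end{equation}
All this holds for any ordering of the indices.

With the largest $\alpha_i$ placed last, the exponent is at most $k-1+\ell_k-2\alpha_k\le k-\max\alpha_i$. So the boxes with $\max\alpha_i>2k$ contribute $O(1)$ in total. There remain $(\log2H)^{O(1)}$ boxes, in which all variables are $H^{O(1)}$. It is enough to bound their exponents.

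We shall also use
\begin{equation}\label{K}
g_{ij}:=2\lambda_{ij}+\sum_{S\supsetneq\{i,j\}}\lambda_S,\qquad K_{ij}:=\ell_i+\ell_j-g_{ij}.
\end{equation}
Thus $K_{ij}$ is the sum of $\lambda_S$ over the sets $S\ne\{i,j\}$ that meet $\{i,j\}$.

\subsection{Proof of \eqref{Tk}}
Put $c_i:=\ell_i-\alpha_i$ and $n_i:=\ell_i-2\alpha_i$, both of which are at most $1$. We have $|\rho_i|\le D^{-2c_i}$. The rational $\rho_i+\rho_j$ is non-zero and, by \eqref{integral}, has denominator $\ll D^{2K_{ij}}$. So in a non-empty box
\begin{equation}\label{cut}
K_{ij}\ge\min(c_i,c_j),
\end{equation}
up to an error $O(1/\log D)$. This error affects only constants and we omit it. We order the indices uniformly at random and show that $\E\sum\beta_j\le k/3$.

For each $j$ choose $i=i(j)\ne j$ with $\lambda_{ij}$ maximal. With
\[ h_{ij}:=\sum_{S\supseteq\{i,j\}}\Big(\frac6{|S|}-1\Big)^+\lambda_S\le g_{ij}, \]
we claim that
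\begin{equation}\label{mean}
\E(u_j-v_j)^+\le\tfrac13\ell_j+\tfrac16(h_{ij}-\ell_j)^+.
\end{equation}
The left side is subadditive and homogeneous in the masses $(\lambda_S)_{S\ni j}$. For a single set $S$ of mass $1$ it equals $1/|S|$. Next consider a \emph{couple}, meaning a pair $\{i',j\}$ and a set $S\ni j$ of size $m$ with $i'\notin S$, each of mass $1$. Since $(u-v)^+=u-\min(u,v)$, a couple gives
\[ \frac12+\frac1m-\frac2{m(m+1)}\le\frac23. \]
So couples, and single sets of size at least $3$, give at most a third of their mass.

If $\lambda_{ij}$ is at most half the total mass of the pairs containing $j$, then those pairs split into couples: lay their masses round a circle and match opposite points. In that case \eqref{mean} follows. Otherwise couple $\{i,j\}$ with the other pairs, and then with the larger sets that avoid $i$. If this uses up $\lambda_{ij}$ we are again done. If it does not, let $t$ be the mass of the sets containing $j$ but not $i$. The expectation is then at most
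\[ \frac t6+\sum_{S\supseteq\{i,j\}}\frac{\lambda_S}{|S|}\le\frac{\ell_j+h_{ij}}6. \]
This proves \eqref{mean}.

If $n_j>0$, then $(x-2\alpha_j)^+\le x^+n_j/\ell_j$ for $x\le\ell_j$. So \eqref{beta} and \eqref{mean} give
\[ \E\beta_j\le\frac{n_j}3+\frac{z_j}6,\qquad z_j:=\frac{n_j}{\ell_j}(h_{ij}-\ell_j)^+\le\min\big(1,(h_{ij}-\ell_j)^+\big). \]
If $n_j\le0$, put $z_j:=0$. Let $\omega_j:=\E u_j=\sum_{S\ni j}\lambda_S/|S|$. Since $(u_j-\alpha_j)^+\le u_jc_j^+/\ell_j$, the second bound in \eqref{beta} gives
\begin{equation}\label{large}
\E\beta_j\le\omega_j(2c_j^+/\ell_j-1)\le0\qquad(n_j\le0),
\end{equation}
where the middle expression is read as $0$ if $\ell_j=0$.

We now charge each $z_j$ to the index $i(j)$. Let
\[ L_i:=\{j:z_j>0,\ i(j)=i\},\qquad W_i:=\sum_{j\in L_i}(z_j-1+c_j). \]
Then $\E\sum\beta_j\le\sum B_i$, where
\[ B_i:=\frac{n_i}3+\frac{1-c_i}6+\frac{W_i}6\quad(n_i>0),\qquad B_i:=\E\beta_i+\frac{W_i}6\quad(n_i\le0). \]
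If $L_i=\{j\}$, then \eqref{K} and \eqref{cut} give $z_j\le\ell_i-K_{ij}\le\alpha_i+1-c_j$. So $W_i\le\min(1,\alpha_i)$ whenever $|L_i|\le1$. If $|L_i|\ge2$, we use $z_j-1+c_j\le h_{ij}-1$ together with $(m-1)(6/m-1)^+\le\min(2,6/m)$ for integers $m\ge2$. This gives
\[ W_i\le6\min(\ell_i/3,\omega_i)-2\le2\alpha_i. \]
Hence $B_i\le(1+c_i)/6\le1/3$ if $n_i>0$. If $n_i\le0$ and $|L_i|\le1$, then $B_i\le1/6$. In the remaining case \eqref{large} gives
\[ B_i\le\frac{2c_i^+}{\ell_i}\min(\ell_i/3,\omega_i)-\frac13\le\frac13. \]
So some ordering gives exponent at most $k/3$.

\subsection{Proofs of \eqref{T4} and \eqref{T5}}
Let $k\in\{4,5\}$ and $\Delta:=\max\ell_i$. We count $(\rho_1,\rho_2,\rho_3)$ in a different way. For non-empty $I\subseteq\{1,2,3\}$ let $F_I$ be the product of the $e_S$ with $S\cap\{1,2,3\}=I\ne S$. Let $\xi_0,\xi_1,\xi_2,\xi_3$ be the sums of the $\lambda_S$ belonging to
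\[ F_{123},\qquad F_1F_{23},\qquad F_2F_{13},\qquad F_3F_{12} \]
respectively. Put $\tau_3:=\lambda_{13}+\lambda_{23}$, define $\tau_1,\tau_2$ similarly, and let
\[ K:=\xi_0+\xi_1+\xi_2+\xi_3,\qquad\eta:=\xi_1+\xi_2+\tau_3,\qquad\psi(y,t):=\min\big(y,\max(t,y-t)\big). \]

First choose $a_1$, at no cost. Write $d_1=e_{12}mx$ and $d_2=e_{12}my$, where
\[ m=e_{123}F_{12}F_{123},\qquad x=e_{13}F_1F_{13},\qquad y=e_{23}F_2F_{23}. \]
Then $xy\asymp D^\eta$, and $e_{12}^2$ divides the non-zero integer $a_2x^2+a_1y^2$. We may choose $a_2,x,y$ freely and find $e_{12}$ as a divisor. Alternatively we may choose $e_{12}$ and apply \eqref{cong1}. So these four variables cost $\psi(\eta,\lambda_{12})$.

Now $r=e_{13}e_{23}F_{13}F_{23}$ and $c=(mr)^2(\rho_1+\rho_2)$ are known. The denominator of $c$ is coprime to $e_{13}e_{23}e_{123}$, and
\[ 0\ne\rho_1+\rho_2+\rho_3=\frac{a_3F_{12}^2+cF_3^2}{(mrF_3)^2}. \]
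By \eqref{integral} the numerator vanishes modulo $(e_{13}e_{23}e_{123})^2$. We may apply \eqref{cong1} to $(a_3,F_{12},F_3)$ with $q=e_{13}e_{23}$ and then find $e_{123}$ as a divisor. Alternatively we may choose $e_{123}$ first and include it in $q$. Finally we choose $F_{123}$. So the first three fractions, with all the $e_S$ occurring in them, cost at most
\begin{equation}\label{N}
N:=\xi_0+\psi(\eta,\lambda_{12})+\psi\big((\xi_3-2\tau_3)^+,\lambda_{123}\big).
\end{equation}

We claim that, after permuting $1,2,3$,
\begin{equation}\label{Nbound}
N\le\max\big(K,\tfrac13(2\Delta+K)\big).
\end{equation}
If $\xi_i\ge2\tau_i$ for some $i\in\{1,2,3\}$, label that index $3$; then $N\le K$. Otherwise the last term of \eqref{N} vanishes for every labelling, and
\[ N\le\xi_0+\max\big(\eta-\lambda_{12},\min(\eta,\lambda_{12})\big). \]
Let $\xi=\xi_1+\xi_2+\xi_3$ and $\Lambda=\lambda_{12}+\lambda_{13}+\lambda_{23}$, so that $3\xi_0+\xi+2\Lambda\le3\Delta$. By averaging, some labelling has
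\[ \xi_0+\eta-\lambda_{12}\le\xi_0+\tfrac23\xi+\tfrac13\Lambda\le\tfrac12(\Delta+K). \]
Also $2\xi_0+\eta+2\lambda_{12}\le2\Delta$, so
\[ \xi_0+\min(\eta,\lambda_{12})\le\xi_0+\tfrac13(\eta+2\lambda_{12})\le\tfrac13(2\Delta+K). \]
Since $\frac12(\Delta+K)$ lies between $K$ and $\frac13(2\Delta+K)$, this proves \eqref{Nbound}.

For $k=4$ arrange that $\ell_4=\Delta$. Then $K=\Delta$, so the exponent is at most $\Delta-2\alpha_4\le1$. This is \eqref{T4}.

For $k=5$ we have $K=K_{45}$, and only $a_4,a_5,e_{45}$ remain. If we choose $a_4,a_5$ freely, then the known non-zero value of $\rho_4+\rho_5$ determines $e_{45}$. This costs $0$. Alternatively we use \eqref{step}. As $v_4-u_4=\ell_5-K$, this costs at most $(\ell_5-K)^+-2\alpha_5$. Averaging the two bounds with weights $1/4$ and $3/4$, and using $\alpha_5\ge\ell_5-1$, we find that the exponent is at most $3/2+\Phi$, where
\[ \Phi:=\min_{\text{labellings}}\Big(N+\tfrac34(\ell_5-K)^+-\tfrac32\ell_5\Big). \]
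The function $\Phi$ is continuous and homogeneous of degree one in the $\lambda_S\ge0$. We show that it is negative on the compact set $\Delta=1$. Then $\Phi\le-\kappa\Delta$ for some absolute $\kappa>0$. The exponent is also trivially at most $\sum\lambda_S\le5\Delta/2$, so \eqref{T5} will follow.

Suppose that $\Delta=1$ and $\Phi\ge0$. Whenever $\ell_5=1$, \eqref{Nbound} gives a labelling of the first three indices with
\[ N+\tfrac34(1-K)^+\le\max(K,17/12). \]
Any of the other four indices may be placed fourth, so $K_{j5}\ge3/2$ for all $j\le4$. But by \eqref{K}
\[ \sum_{j\le4}K_{j5}=\sum_{j\le4}\ell_j+4-\sum_{S\ni5}\max(2,|S|-1)\lambda_S\le6. \]
So equality holds throughout. In particular every $\ell_j$ is $1$, and the argument applies with any index last. Therefore $K_{ij}=3/2$ and $g_{ij}=1/2$ for all $i\ne j$, and $\lambda_S=0$ for $|S|\ge4$.

In every labelling we now have
\[ \xi_0=0,\qquad\lambda_{12}\le\tfrac14,\qquad\eta=1+2\lambda_{12},\qquad\xi_3=\tfrac12-2\lambda_{12}+\tau_3. \]
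So \eqref{N} gives $N\le(1+\lambda_{12})+(\frac12-2\lambda_{12})$. As $\Phi\ge0$, every $\lambda_{ij}$ must vanish. Only triples remain, so $\sum\lambda_S=5/3$ and $\lambda_{123}=5/3-K=1/6$. Then $N=1+\psi(1/2,1/6)=4/3$, a contradiction.

\section{Proof of Lemma \ref{mellin}}
Let $\bb$ run over the primitive triples of non-zero integers with sum zero. Their entries are pairwise coprime. Let $l\le m<n=l+m$ be the numbers $|b_i|$ in order, and put $|\bb|=n$. Write
\[ b_i=a_iy_i^2\quad(a_i\text{ squarefree},\ y_i>0),\qquad a:=|a_1a_2a_3|,\qquad y:=y_1y_2y_3. \]

We need two bounds for the equation $a_1y_1^2+a_2y_2^2+a_3y_3^2=0$, which are Lemmas 2 and 4 of Le Boudec \cite{lb}; the first is credited there to Browning. Let $U_i,V_i\ge1$. For fixed pairwise coprime non-zero coefficients, the number of primitive solutions with $|y_i|\le V_i$ is
\begin{equation}\label{conic}
\ll|a_1a_2a_3|^\epsilon\Big(1+\frac{V_1V_2V_3}{|a_1a_2a_3|}\Big)^{1/3}.
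\end{equation}
The number of solutions with $0<|a_i|\le U_i$, $0<|y_i|\le V_i$ and the $a_iy_i$ pairwise coprime is $\ll(U_1U_2U_3)^{2/3+\epsilon}(V_1V_2V_3)^{1/3}$. Splitting the $a_i$ dyadically, we deduce that
\begin{equation}\label{allconics}
\#\{\bb:|\bb|\le B,\ a\le A\}\ll A^{1/2}B^{1/2+\epsilon}.
\end{equation}

Each solution in \eqref{fourier} with $k=3$ is uniquely $t\bb$ with $t$ a positive rational. Its Mellin transform is $t^{s-3}I(\bb,s)\prod g(tb_i)$, where
\[ I(\bb,s):=\int_0^\infty\hat\varphi(b_1\xi)\hat\varphi(b_2\xi)\hat\varphi(b_3\xi)\,\xi^{2-s}d\xi. \]
The sum over $t$ of $t^{s-3}\prod g(tb_i)$ is the Euler product $\zeta(2)^{-3}\prod_pL_p$. With $Y=p^{3-s}$ and $\theta=1/(p^2-1)$, summing over the exponent of $p$ in $t$ gives
\begin{equation}\label{local}
L_p=\frac Y{Y-1}+\begin{cases}-\theta^3Y-\theta^3Y^2&p\nmid ay,\\ \theta^2Y-\theta^3Y^2&p\mid a,\ p\nmid y,\\ \theta^2Y+\theta^2Y^2&p\mid y.\end{cases}
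\end{equation}
We define
\begin{equation}\label{Z}
P(\bb,s):=\frac1{\zeta(2)^3}\prod_p\frac{L_p}{1-p^{-2s}},\qquad Z(s):=\sum_\bb I(\bb,s)P(\bb,s).
\end{equation}

\subsection{Proofs of (a) and (b)}
We work in a closed substrip of $0<\sigma<1$. The factors of $P$ are $1+O(p^{-1-\sigma})$ for $p\nmid y$, and $O(p^{2-2\sigma})$ for $p\mid y$. So $P$ is holomorphic and $\ll y^{2-2\sigma+\epsilon}$. Also
\[ I(\bb,s)\ll\int_0^\infty\prod_i\min\Big(1,\frac1{|b_i\xi|}\Big)\xi^{2-\sigma}d\xi\ll l^{\sigma-1}n^{-2}. \]
Since $ay^2\asymp ln^2$, the product of these bounds is $\ll n^{-2\sigma+\epsilon}a^{\sigma-1}$. By \eqref{allconics}, the terms with $n\asymp B$ and $a\asymp A\ll B^3$ contribute
\begin{equation}\label{dyadic}
\ll B^{1/2-2\sigma+\epsilon}A^{\sigma-1/2}\ll B^\epsilon\big(B^{1/2-2\sigma}+B^{\sigma-1}\big).
\end{equation}
So $Z$ is holomorphic for $1/4<\sigma<1$. For $\sigma>1/2$ the sum over $t$ is $\ll y^{2-2\sigma+\epsilon}$ even with absolute values. This justifies the rearrangement and proves (a).

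For a smooth weight the functions $\xi\mapsto\prod\hat\varphi(b_i\xi/n)$ form a bounded set in the Schwartz space. Integration by parts gives $I\ll_jn^{\sigma-3}|s|^{-j}$, which proves (b) in this case.

For the sharp weight, the identity $4\sin x\sin x'\sin(x+x')=\sin2x+\sin2x'-\sin2(x+x')$ gives
\begin{equation}\label{sharp}
I(\bb,s)=\frac{(2\pi)^s\Gamma(1-s)\sin(\pi s/2)}{4\pi^3s}\cdot\frac{l^s+m^s-n^s}{lmn}.
\end{equation}
The first factor is $\ll|s|^{-1/2-\sigma}$, and $m^s-n^s\ll n^\sigma\min(1,|s|l/n)\le n^\sigma(|s|l/n)^{\sigma-\eta}$. So $I\ll|s|^{-1/2-\eta}l^{\sigma-1}n^{-2+\eta}$. For small $\eta$ the power saving in \eqref{dyadic} absorbs $n^\eta$, and (b) follows.

\subsection{Proofs of (c) and (d)}
Let $1/4\le\sigma\le1/2$. For $p\ge3$,
\[ \Big|\frac Y{Y-1}\Big|\ge\frac1{1+3^{-5/2}}>0.93,\qquad\theta^3(|Y|+|Y|^2)\le\frac{p^{-13/4}+p^{-1/2}}{(1-p^{-2})^3}<0.87. \]
For $p=2$ the first case of \eqref{local} does not occur, since some $b_i$ is even. In the second case
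\[ L_2=\frac{Y(24+4Y-Y^2)}{27(Y-1)},\qquad5<|Y|<7, \]
and the roots $2\pm\sqrt{28}$ lie outside this annulus. We draw two conclusions. First, $P((1,1,-2),s)\ne0$. Second, all local factors are positive for real $s$, and
\[ P(\bb,\sigma)\gg\rad(y)^{2-2\sigma}. \]

For a positive weight $I(\bb,\sigma)\ge0$, and $I(\bb,\sigma)\gg n^{\sigma-3}$ when $l\asymp n$. This follows from \eqref{sharp} in the sharp case and from the definition in the smooth case. So for (c) we may keep only the Pythagorean triples
\[ \bb=\big((u^2-v^2)^2,\ (2uv)^2,\ -(u^2+v^2)^2\big), \]
with $u,v$ coprime and of opposite parity, $R<v\le2R$ and $3R<u\le4R$. Here $R$ runs over large powers of $2$. For each $R$ there are $\gg R^2$ such triples, and
\[ l\asymp n\asymp R^4,\qquad y=2uv(u-v)(u+v)(u^2+v^2)\asymp R^6. \]

The five factors of $y/2$ are pairwise coprime. The coprime pairs for which a prime power $q\ll R^2$ divides one of them lie in $O(1)$ lattices of determinant $q$, so there are $O(R^2/q)$ of them. The mean of $\log(y/\rad y)$ is therefore $\ll1+\sum_p\sum_{j\ge2}p^{-j}\log p\ll1$. So at least half the triples have $\rad y\gg R^6$, and
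\[ Z(\sigma)\gg\sum_RR^2R^{4(\sigma-3)}R^{6(2-2\sigma)}=\sum_RR^{2-8\sigma}. \]
This is (c).

For (d), let $\mathfrak m$ be the complex measure on $(\mathbb R\setminus\{0\})^3$ which equals $P(\bb,s_0)\xi^{2-s_0}d\xi$ on each ray $\{\xi\bb:\xi>0\}$ and is zero elsewhere. It is symmetric in the coordinates. By the proof of (a), $\prod\min(1,1/|\xi_i|)$ is $|\mathfrak m|$-integrable, and
\[ Z(s_0)=\int\hat\varphi\otimes\hat\varphi\otimes\hat\varphi\,d\mathfrak m. \]
Suppose this vanishes for every smooth weight. By polarisation, linearity and density, $\mathfrak m$ annihilates every product of three Schwartz functions. So $\mathfrak m=0$. But the rays are disjoint and $P((1,1,-2),s_0)\ne0$, a contradiction.

\subsection{Proof of (e)}
Let the weight be smooth and let $1/5\le\sigma\le1/3$. Fix a smooth $W$ supported in $[1/2,1]$ with $\int W(x)dx/x=1$. For real triples put
\[ G(\bb):=W(\max|b_i|)\,|b_1b_2b_3|^{1-s}I(\bb,s). \]
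As a function of the $|b_i|^{1/2}$, this is bounded and Lipschitz with constants $O_j(|s|^{-j})$. Every bound below for a sum involving $G$ contains this factor, which we leave unwritten.

For fixed $\ba=(a_1,a_2,a_3)$, the local factor of $P(\bb,s)y^{2s-2}$ depends only on the power of $p$ in $y$. By \eqref{local} it is $1+O(p^{-1-\sigma})$ if $p\nmid y$, it is $1+O(p^{-2\sigma})$ if $p\,\|\,y$, and it is always $O(1)$. Hence
\[ P(\bb,s)=y^{2-2s}\sum_{r\mid y}h_\ba(r),\qquad h_\ba(r)\ll r^\epsilon\prod_{p\|r}p^{-2\sigma}, \]
with $h_\ba(r)$ holomorphic in $s$. Since $|b_1b_2b_3|^{1-s}I(\bb,s)$ is homogeneous of degree $-2s$, for $\sigma>1/4$ we have
\begin{equation}\label{ZB}
Z(s)=\int_1^\infty\sum_{\ba,r}S_{\ba,r}(B)\frac{dB}{B^{2s+1}},\qquad S_{\ba,r}(B):=a^{s-1}h_\ba(r)\sum_{\mathbf y:\ r\mid y}G(\bb/B).
\end{equation}
Here $a$ is squarefree and $\mathbf y$ runs over the positive primitive solutions of $\sum a_iy_i^2=0$. For squarefree $a$ these give exactly the primitive $\bb$. We shall prove
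\begin{align}
\sum_{\max(a,r)>T}|S_{\ba,r}(B)|&\ll B^{1/2+\epsilon}T^{-1/60},\label{tail}\\
S_{\ba,r}(B)&=c_{\ba,r}(s)B^{1/2}+O\big((ar)^{O(1)}B^{1/3}\big),\label{asymp}
\end{align}
with $c_{\ba,r}$ holomorphic.

Granting these, take $B$ to be a large power of $T$. Then the sum of $|c_{\ba,r}|$ over $T<\max(a,r)\le2T$ is $\ll T^{-1/61}$, so $c(s)=\sum c_{\ba,r}(s)$ is holomorphic. Next take $T$ to be a small power of $B$. This gives
\[ \sum_{\ba,r}S_{\ba,r}(B)=c(s)B^{1/2}+O(B^{1/2-\kappa}) \]
for some small absolute $\kappa>0$. By \eqref{ZB}, $Z(s)-c(s)/(2s-1/2)$ is holomorphic and rapidly decaying for $\sigma>1/4-\kappa/2$. This is (e).

To prove \eqref{tail}, note first that by \eqref{allconics} the terms with $a>T^{1/10}$ contribute $\ll B^{1/2+\epsilon}T^{-1/60}$. Now fix $\ba$, so that there are $\ll B^{1/2+\epsilon}$ relevant $\mathbf y$ by \eqref{conic}, and let $r>T$. If $\prod_{p\|r}p>T^{1/2}$, then $h_\ba(r)\ll B^\epsilon T^{-1/5}$. Otherwise some $y_i$ has a squarefull divisor $q$ with $T^{1/6}<q\le B^{1/2}$. Applying \eqref{conic} with $a_iq^2$ in place of $a_i$, we see that each $q$ arises for $\ll B^{1/2+\epsilon}/q$ solutions. The sum of $1/q$ is $\ll T^{-1/12}$. So the terms with $a\le T^{1/10}$ contribute
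\[ \ll B^{1/2+\epsilon}T^{-1/12}\sum_{a\le T^{1/10}}a^{-2/3}\ll B^{1/2+\epsilon}T^{-1/20}. \]

To prove \eqref{asymp} we may assume that the conic has a rational point. By Holzer's theorem \cite{holzer} it then has a non-zero integer solution with all $|y_i|\le a^{1/2}$. Projection from this point parametrises the conic by three linearly independent integral quadratic forms $q_i(u,v)$, with coefficients $\ll a^{O(1)}$. Let $R\ll a^{O(1)}$ be the absolute value of their determinant. Then $Ru^2$ and $Rv^2$ are integer combinations of the $q_i$, again with coefficients $\ll a^{O(1)}$.

So, up to signs, the primitive solutions correspond to the coprime pairs $(u,v)$ through $y_i=q_i(u,v)/d$, where $d=(q_1,q_2,q_3)$ divides $R$. Solutions with a zero coordinate have $G=0$. Both $d$ and the condition $r\mid y$ depend only on $(u,v)$ modulo $Rr$. On each residue class, $G(\bb/B)$ is a fixed function of $(u,v)/B^{1/4}$ whose support has radius $\ll a^{O(1)}$ and whose Lipschitz constant is $\ll a^{O(1)}$.

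Remove the condition $(u,v)=1$ by M\"obius inversion and compare each lattice sum with its integral. Each class then contributes a constant multiple of $B^{1/2}$, holomorphic in $s$, with error $O(a^{O(1)}B^{1/4}\log2B)$. Summing over the $(Rr)^2$ classes gives \eqref{asymp}.

\end{document}
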